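\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}\newcommand{\cH}{\mathcal H}\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}\newcommand{\sD}{\mathsf D}\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}\newcommand{\sH}{\mathsf H}\newcommand{\sN}{\mathsf N}
\newcommand{\sZ}{\mathsf Z}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}

\begin{document}

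\title[Optimal transport maps for $\beta$-matrix models]{Optimal transport maps for $\beta$-matrix models:\\ regularity and asymptotic expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the optimal (Brenier) map between two one-cut non-critical $\beta$-matrix models, for any $\beta>0$ and without convexity assumptions. For $C^2$ potentials we prove that it is bi-Lipschitz, with a constant independent of the dimension $N$, outside a set of probability $e^{-cN}$. An exceptional set of this size cannot be avoided in general. For smoother potentials we expand the map in powers of $1/N$, to any order and without logarithmic losses. Thus the structure that Bekerman, Figalli and Guionnet obtained for approximate transport maps holds for an exact one, namely the optimal one.
\end{abstract}
\maketitle

\section{Introduction.}

Let $\beta>0$, and let $V:\R\to\R$ be a potential, that is, a continuous function with $V(x)/\log|x|\to+\infty$ at infinity. The associated $\beta$-matrix model is
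\[
\PP^N_V(d\lambda):=\frac1{Z^N_V}\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-N\sum_iV(\lambda_i)}\,d\lambda_1\cdots d\lambda_N .
\]
If $U$ is a second potential, there is a unique gradient of a convex function $T^N=\nabla\phi^N$ which sends $\PP^N_V$ onto $\PP^N_U$. It is the optimal map for the quadratic cost \cite{Br}. This paper describes how $T^N$ depends on $N$.

Bekerman, Figalli and Guionnet \cite{BFG} pointed out that the general theory does not answer this question. Caffarelli's contraction theorem \cite{Ca} needs an upper bound on the Hessian of the source Hamiltonian, which blows up when two eigenvalues meet. It also needs a convex target Hamiltonian. They therefore constructed an approximate transport. For one-cut non-critical potentials with $V',U-V\in C^{30}$, \cite[Theorem 1.4]{BFG} gives a map with components $T_0(\lambda_i)+N^{-1}X_1^{N,i}+N^{-2}X_2^{N,i}$ which sends $\PP_V^N$ to within $C(\log N)^3/N$ of $\PP_U^N$ in total variation, and such that
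\begin{equation}\label{eq:BFG}
\|X_1^{N,i}\|_{L^4}\le C\log N,\quad \|X_2^N\|_{L^2}\le C\sqrt N(\log N)^2,\quad \frac{|X_1^{N,i}-X_1^{N,j}|}{|\lambda_i-\lambda_j|}\le C\sqrt N\log N,
\end{equation}
the last bound holding with very high probability.

We show that the optimal map itself has this form, so that there is no error in the transport. The three right hand sides in \eqref{eq:BFG} become $C$, $C\sqrt N$, and a random variable of order one. We also continue the expansion to all orders, and we prove a dimension-free regularity estimate for $T^N$ which needs only two derivatives of the potentials.

\medskip
Changes of variables were introduced in the study of universality in \cite{BFG} and, independently, by Shcherbina \cite{Sh}. See \cite{BEY2,BH} for other approaches. Approximate transports were then built for multi-cut models \cite{Be} and for several-matrix models \cite{FG}. The results on exact maps that we know of concern $\beta=2$ and convex potentials close to the quadratic one, but they allow several matrices. In that setting Guionnet and Shlyakhtenko \cite{GS} identified the limit of the optimal maps, and Jekel, Nikitopoulos and Parraud \cite{JNP} obtained an expansion for maps built from the Langevin semigroup. Caffarelli's theorem has been extended to measures with certain common symmetric factors \cite{KM} and to log-Lipschitz perturbations \cite{Gw}, but these results give no uniform bound here.

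Our regularity proof rests on two observations. First, at the points which matter in a maximum principle, permutation symmetry makes each singular term of the target dominate the corresponding term of the source. Second, near equilibrium, the repulsion between distant eigenvalues is enough to compensate for the non-convexity of the potential. We use the convex envelope form of the maximum principle, as in \cite{ALL}. Related proofs of contraction estimates, through the convex order, appear in \cite{Go,Cr}. Convexifying a log-gas by a penalization is an idea from \cite{BEY1}, although our penalization is different.

For the expansion we borrow from \cite{BFG} the ansatz of a polynomial in the fluctuations of the empirical measure. We insert it in the full Monge--Amp\`ere equation instead of its linearization. To pass from approximate to exact solutions we localize the two-map Talagrand inequality of Kolesnikov \cite{Ko}; see also \cite{FN}.

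\medskip
We turn to the precise statements. The equilibrium measure $\mu_V$ is the minimizer of
\[
I_V(\mu):=\int V\,d\mu-\frac\beta2\iint\log|x-y|\,d\mu(x)\,d\mu(y).
\]
It is characterized by the fact that, for some constant $c_V$, the effective potential
\[
\cJ_V(x):=V(x)-\beta\int\log|x-y|\,d\mu_V(y)-c_V
\]
is nonnegative and vanishes on its support. Apart from the regularity, our assumption is that of \cite{BFG}.

\begin{hypo}\label{hyp}
The support of $\mu_V$ is an interval $[a_V,b_V]$, its density is
\[
\rho_V(x)=S_V(x)\sqrt{(x-a_V)(b_V-x)}\qquad\text{with }\inf S_V>0,
\]
and $\cJ_V>0$ outside $[a_V,b_V]$. The potential $V$ is of class $C^2$ near $[a_V,b_V]$.
\end{hypo}

Unless we say otherwise, regularity of a potential refers to a neighborhood of the support. Throughout, $|\cdot|$ is the Euclidean norm, $N$ is large, and $C,c>0$ do not depend on $N$.

\begin{thm}\label{thm:lip}
Let $\beta>0$ and let $V,U$ satisfy Hypothesis \ref{hyp}. There are permutation invariant sets $G_N\subset\R^N$ with $\PP_V^N(G_N)\ge1-e^{-cN}$ such that
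\[
C^{-1}|\lambda-\lambda'|\le|T^N(\lambda)-T^N(\lambda')|\le C|\lambda-\lambda'|\qquad\forall\,\lambda,\lambda'\in G_N .
\]
In particular $C^{-1}\le (T^{N,i}(\lambda)-T^{N,j}(\lambda))/(\lambda_i-\lambda_j)\le C$ for all $\lambda\in G_N$ and $i\ne j$.
\end{thm}

For a uniformly convex target no exceptional set is needed, while in general its size cannot be improved.

\begin{prop}\label{prop:sharp}
Let $\beta>0$.
\begin{enumerate}
\item If the potentials $V,U\in C^2(\R)$ satisfy $V''\le\kappa_1$ and $U''\ge\kappa_0>0$, then $T^N$ is $\sqrt{\kappa_1/\kappa_0}$-Lipschitz on $\R^N$.
\item Let $V(x)=\beta x^2/4$ and $\alpha>0$. There is a smooth $U$ satisfying Hypothesis \ref{hyp} with the following property. If maps commuting with permutations send $\PP_V^N$ onto $\PP_U^N$ and are $e^{o(N)}$-Lipschitz on permutation invariant sets $G_N$, then $\PP_V^N(G_N^c)\ge e^{-\alpha N-o(N)}$.
\end{enumerate}
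\end{prop}

Let $T_0$ be the increasing map sending $\mu_V$ onto $\mu_U$, extended to a diffeomorphism of $\R$ as in Section \ref{sec:red}. Set $L_N:=\frac1N\sum_i\delta_{\lambda_i}$ and $M_N:=N(L_N-\mu_V)$. For a signed measure $m$ we write $m(f):=\int f\,dm$ and
\[
\|m\|^2:=\int_\R|m(e^{i\xi\cdot})|^2\,\frac{d\xi}{(1+\xi^2)^2}.
\]

\begin{thm}\label{thm:exp}
Let $\beta>0$, let $K\ge0$ be an integer, and let $V,U$ satisfy Hypothesis \ref{hyp}. Assume that they are of class $C^6$ if $K=0$, $C^{20}$ if $K=1$, and $C^\infty$ if $K\ge2$. There are functions
\[
\tau_k(x;m)=\sum_{n=0}^k\int z_{k,n}(x,y_1,\dots,y_n)\,dm(y_1)\cdots dm(y_n),\qquad 1\le k\le K,
\]
independent of $N$, such that the map $\hat T^{N,i}(\lambda):=T_0(\lambda_i)+\sum_{k=1}^KN^{-k}\tau_k(\lambda_i;M_N)$ satisfies
\begin{equation}\label{eq:main}
\bigg(\int\frac1N\sum_{i=1}^N|T^{N,i}-\hat T^{N,i}|^2\,d\PP_V^N\bigg)^{1/2}\le\frac C{N^{K+1}}
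\end{equation}
and
\begin{equation}\label{eq:main2}
\int\min\big(1,\|DT^N-D\hat T^N\|_{HS}^2\big)\,d\PP_V^N\le\frac C{N^{2K}},\qquad\|\hat T^N_\#\PP_V^N-\PP_U^N\|_{TV}\le\frac C{N^K}.
\end{equation}
Moreover, for all $s\ge0$,
\begin{equation}\label{eq:tails}
\|\tau_k(\cdot\,;M_N)\|_{C^5(\R)}\le C(1+\|M_N\|)^k,\qquad\PP_V^N(\|M_N\|\ge s)\le Ce^{-cs^2}+e^{-cN}.
\end{equation}
\end{thm}

Taking $K=1$, $X_1^{N,i}:=\tau_1(\lambda_i;M_N)$ and $X_2^N:=N^2(T^N-\hat T^N)$ gives the improvement of \eqref{eq:BFG} announced above. The coefficient $\tau_1$ is given by \eqref{eq:tau1}.

As a by-product we improve the rates $N^{-1/2}(\log N)^2$ and $N^{-1/3}\log N$ of \cite[Theorem 1.5]{BFG}. Let $P_V$ be the law of the increasingly ordered eigenvalues under $\PP_V^N$.

\begin{cor}\label{cor:univ}
Let $V,U\in C^{20}$ satisfy Hypothesis \ref{hyp}, and let $f:\R^n\to\R$ be Lipschitz with compact support. Then, uniformly in $1\le i\le N-n$,
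\begin{gather*}
\bigg|\int f\Big(\big(N(\lambda_{i+k}-\lambda_i)\big)_{k\le n}\Big)dP_U-\int f\Big(\big(NT_0'(\lambda_i)(\lambda_{i+k}-\lambda_i)\big)_{k\le n}\Big)dP_V\bigg|\le\frac{C_f}N,\\
\bigg|\int f\Big(\big(N^{2/3}(\lambda_k-a_U)\big)_{k\le n}\Big)dP_U-\int f\Big(\big(N^{2/3}T_0'(a_V)(\lambda_k-a_V)\big)_{k\le n}\Big)dP_V\bigg|\le\frac{C_f}{N^{1/3}}.
\end{gather*}
\end{cor}

\begin{rem}
We do not expect the exponents $6$ and $20$ to be optimal, and we do not know whether \eqref{eq:main} holds with $K=0$ for $C^2$ potentials. We make no claim on the smoothness of $T^N$ across the hyperplanes $\{\lambda_i=\lambda_j\}$. The derivative $DT^N$ is understood almost everywhere.
\end{rem}

The rest of the paper is organized in five sections. Section \ref{sec:conv} proves that the Hamiltonian is uniformly convex near equilibrium. Section \ref{sec:MA} gives a global Lipschitz bound between penalized models. In Section \ref{sec:stab} we compare approximate and exact maps and prove Theorem \ref{thm:lip}. Section \ref{sec:approx} constructs $\hat T^N$, and Section \ref{sec:univ} concludes the proofs of Theorem \ref{thm:exp} and Corollary \ref{cor:univ}.

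\section{Convexity near equilibrium}\label{sec:conv}

Everything stated for $V$ in this section also applies to $U$, and we choose the constants to work for both.

\subsection{Reducing the problem}\label{sec:red}
An increasing affine change of variable, applied to all coordinates of the source or of the target, preserves gradients of convex functions. So we assume that both supports are $[-2,2]$.

Write $f[x,y]:=(f(x)-f(y))/(x-y)$. The classical formula \cite{Tr,Jo}
\[
S_V(x)=\frac1{\beta\pi^2}\int_{-2}^2V'[x,y]\frac{dy}{\sqrt{4-y^2}}
\]
shows that $S_V\in C^{r-2}$ if $V\in C^r$, $r\ge2$. On $[-2,2)$ the distribution function of $\mu_V$ has the form $F_V(x)=(x+2)^{3/2}g(x)$ with $0<g\in C^{r-2}$. Hence $(F_V^{2/3})'=\frac23g^{-1/3}S_V\sqrt{2-x}$ is positive and $C^{r-2}$. Arguing likewise at the other endpoint, we see that $T_0=F_U^{-1}\circ F_V$ is a $C^{r-1}$ diffeomorphism of $[-2,2]$. We extend it to a $C^{r-1}$ diffeomorphism of $\R$ which is the identity outside a compact set. The quantiles $\gamma_i^V:=F_V^{-1}(i/N)$ satisfy, for $i<j$,
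\begin{equation}\label{eq:quant}
\gamma^V_j-\gamma^V_i\ge c_1\frac{j-i}N,\qquad L_0^{-1}\le\frac{\gamma^U_j-\gamma^U_i}{\gamma^V_j-\gamma^V_i}\le L_0 .
\end{equation}

Let $\Omega:=\{x_1<\dots<x_N\}$, and let $x^\uparrow$ be the increasing rearrangement of $x\in\R^N$. Set
\[
d_V(x):=N^{-1/2}|x^\uparrow-\gamma^V|,\qquad\cK_V(\delta):=\{x\in\Omega:\ \max_i|x_i-\gamma_i^V|\le\delta\}.
\]
We write the density of $P_V$ as $e^{-H_V}1_\Omega$. By uniqueness $T^N$ commutes with permutations, so by monotonicity it sends almost every point of $\Omega$ into $\Omega$. Thus it also sends $P_V$ onto $P_U$.

We use two known large deviation results.
\begin{itemize}
\item[(LD1)] For any potential, $N^{-2}\log Z_V^N\to-I_V(\mu_V)$, and $L_N$ satisfies a large deviation principle in the weak topology, with speed $N^2$ and good rate function $I_V-I_V(\mu_V)$ \cite[Theorem 2.6.1]{AGZ}.
\item[(LD2)] Under Hypothesis \ref{hyp}, $\limsup\frac1N\log\PP_V^N(\exists i:\lambda_i\in F)\le-\inf_F\cJ_V$ for closed sets $F$, and the matching lower bound holds for open sets \cite[Lemma 3.1]{BG}.
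\end{itemize}
They imply that, for all $\delta>0$ and $q<\infty$,
\begin{equation}\label{eq:loc}
P_V(\cK_V(\delta))\ge1-e^{-c(\delta)N},\qquad\E\max_i|\lambda_i|^q\le C_q .
\end{equation}
For the second bound, (LD1) gives $\E\prod_i(1+|\lambda_i|)^N\le e^{CN^2}$, so that $\E\max|\lambda_i|^{2q}\le e^{2CqN}$. By (LD2), $\PP_V^N(\max|\lambda_i|>R)\le e^{-2CqN}$ for large $R$, and Cauchy--Schwarz concludes.

We next modify $V$ away from the support. The function $\beta\int(x-y)^{-2}d\mu_V(y)$ is lower semicontinuous and infinite on $[-2,2]$. Choose a cutoff $0\le\theta\le1$, supported close enough to $[-2,2]$ and equal to $1$ on some interval $[-2-\delta_0,2+\delta_0]$ with $\delta_0<1$. Define $\tilde V$ by $\tilde V''=\theta V''+1-\theta$ and $\tilde V=V$ on that interval. Then $\tilde V''$ is bounded, and
\begin{equation}\label{eq:tame}
\tilde V''(x)+\beta\int\frac{d\mu_V(y)}{(x-y)^2}\ge1\qquad\forall x\in\R.
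\end{equation}
Integrating twice gives $\cJ_V+\tilde V-V\ge2\omega$, where $\omega:=\frac14\dist(\cdot,[-2,2])^2$. So $\tilde V$ satisfies Hypothesis \ref{hyp}, with $\mu_{\tilde V}=\mu_V$. By \eqref{eq:loc}, the ratio of the densities of $P_{\tilde V}$ and $P_V$ on $\cK_V(\delta_0)$ is a constant equal to $1+O(e^{-cN})$.

The potential $\tilde V-\omega$ also has equilibrium measure $\mu_V$, so (LD1) gives $\int e^{N^2L_N(\omega)}d\PP^N_{\tilde V}=e^{o(N^2)}$. Weak convergence $L_N\to\mu_V$ together with $L_N(\omega)\to0$ implies convergence in the quadratic Wasserstein distance, that is, $d_V\to0$. Therefore
\begin{equation}\label{eq:W2}
\PP^N_{\tilde V}(d_V\ge s)\le e^{-c(s)N^2}\qquad\forall s>0.
\end{equation}

\subsection{Coercivity of the Hessian}

\begin{lem}\label{lem:pos}
For every $f\in L^2(\mu_V)$,
\[
\cH_V[f]:=\int V''f^2\,d\mu_V+\frac\beta2\iint f[x,y]^2\,d\mu_V(x)\,d\mu_V(y)\ge c\int f^2\,d\mu_V .
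\]
\end{lem}

\begin{proof}
Let $f$ be smooth and set $\mu_t:=(\mathrm{Id}+tf)_\#\mu_V$. Since $\mu_V$ is a minimizer,
\[
\frac{t^2}2\cH_V[f]+o(t^2)=I_V(\mu_t)-I_V(\mu_V)=\mu_t(\cJ_V)+\frac\beta2\int_0^\infty|\hat\mu_t-\hat\mu_V|^2\frac{d\xi}\xi .
\]
As $\cJ_V\ge0$, Fatou's lemma gives
\[
\cH_V[f]\ge\beta\int_0^\infty\xi\,|\widehat{f\rho_V}|^2d\xi=\frac\beta2\iint_{\R^2}(f\rho_V)[x,y]^2\,dx\,dy\ge4\beta\int_{-2}^2f^2S_V^2\,dx .
\]
In the last step we kept only the pairs with one point outside $[-2,2]$. This proves the bound for smooth $f$.

Now let $f\in L^2(\mu_V)$ have a finite double integral. Since $\rho_V(x/t)\le C\rho_V(x)$ for $t<1$, the functions $f(t\,\cdot)$ stay bounded in the form norm and converge to $f$ in $L^2(\mu_V)$ as $t\uparrow1$. Each of them is a limit of smooth functions in the form norm, because $f\in H^{1/2}_{loc}(-2,2)$. So $f$ lies in the weak closure, hence in the closure, of the smooth functions.
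\end{proof}

\begin{lem}\label{lem:coer}
There is $\eta\in(0,1)$ such that, for $N\ge1/\eta$, $y\in\overline\Omega$ with $d_V(y)\le\eta$, and $e\in\R^N$,
\[
\sum_i\tilde V''(y_i)e_i^2+\frac\beta N\sum_{j-i\ge\eta N}\frac{(e_j-e_i)^2}{(y_j-y_i+\eta)^2}\ge\eta|e|^2 .
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eta\to0$ and $|e|^2=N$. View $y$ and $e$ as step functions on $(0,1)$. Then $y\to q:=F_V^{-1}$ in $L^2$ and $\|e\|_{L^2}=1$. Along a subsequence, $e\rightharpoonup f\circ q$ with $\mu_V(f^2)\le1$.

Let $k_\eps(x,x'):=\beta(|x-x'|+\eps)^{-2}$ and $a_\eps:=\tilde V''+\int k_\eps(\cdot,x')\,d\mu_V(x')$. By \eqref{eq:tame}, monotone convergence and compactness, $a_\eps\ge1/2$ on $\R$ for small $\eps$. Fix such an $\eps$. Since $k_\eps$ is bounded and Lipschitz, the left hand side divided by $N$ is at least
\[
\int a_\eps(y(s))e(s)^2ds-\iint k_\eps(q(s),q(s'))e(s)e(s')\,ds\,ds'-o(1).
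\]
The double integral converges. In the first one we use that $\sqrt{a_\eps(y)-1/2}\,e$ converges weakly to $\sqrt{a_\eps(q)-1/2}\,f\circ q$. We obtain
\[
0\ge\frac12\big(1-\mu_V(f^2)\big)+\mu_V(V''f^2)+\frac12\iint k_\eps(x,x')(f(x)-f(x'))^2\,d\mu_V(x)\,d\mu_V(x').
\]
Letting $\eps\to0$ contradicts Lemma \ref{lem:pos}.
\end{proof}

Set $\delta_1:=\min(\eta,\delta_0)$. The lemma gives
\begin{equation}\label{eq:convex}
D^2H_V\ge\eta N\quad\text{on the convex set }\cK_V(\delta_1).
\end{equation}
We also need a weak form of level repulsion. With $p_0:=1+\beta/2$,
\begin{equation}\label{eq:rep}
\big\|1_{\cK_V(\delta_1)}(\lambda_{i+1}-\lambda_i)^{-1}\big\|_{L^{p_0}(P_V)}\le CN^2,\qquad\text{hence}\qquad\big\|1_{\cK_V(\delta_1)}\nabla H_V\big\|_{L^{p_0}(P_V)}\le N^C.
\end{equation}
To see this, work under $P_{\tilde V}$, and let $X:=\lambda_{i+1}-\lambda_i$, $Y:=N\sum_j|\tilde V'(\lambda_j)|$ and $\partial:=\sum_{j>i}\partial_j$. Then $\partial X=1$ and $\partial H_{\tilde V}\le Y-\beta/X$. Integrating by parts against $(X+\eps)^{1-p_0}$ gives
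\[
\tfrac\beta2\,\E(X+\eps)^{-p_0}\le\E[Y(X+\eps)^{1-p_0}].
\]
H\"older's inequality and \eqref{eq:loc} then give $\|1/X\|_{p_0}\le CN^2$.

\section{A maximum principle for the Monge--Amp\`ere equation}\label{sec:MA}

\subsection{A criterion}
Let $\mathcal B\subset\R^N$ be the open ball of radius $R$ centered at $0$. Let $e^{-H_0}$ and $e^{-H_1}1_{\mathcal B}$ be permutation invariant probability densities, with $H_0$ locally Lipschitz on $\R^N$ and $H_1$ Lipschitz on $\mathcal B$. By Caffarelli's regularity theory, in the form of \cite[Theorem 1]{CF}, the optimal map $\nabla\phi$ between them is a $C^1$ diffeomorphism of $\R^N$ onto $\mathcal B$, and
\begin{equation}\label{eq:MA}
\log\det D^2\phi=H_1(\nabla\phi)-H_0 .
\end{equation}
The function $\phi$ is permutation invariant, strictly convex and $R$-Lipschitz, and it tends to infinity at infinity. We normalize $\min\phi=0$.

Fix $\Lambda>0$ and set $u(x):=\frac\Lambda2|x|^2-\phi(x)$. For $p\in\R^N$, let $\Sigma_p$ be the convex hull of the set of minimizers of $u(x)-p\cdot x$.

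\begin{lem}\label{lem:max}
Let $z\in\Sigma_p$ and $w:=\Lambda z-p$.
\begin{enumerate}
\item[(a)] We have $w\in\mathcal B$, and $(z-x)\cdot(\nabla\phi(x)-w)\le R^2/\Lambda$ for all $x\in\R^N$.
\item[(b)] If $p_i=p_j$, then $w_j-w_i=\Lambda(z_j-z_i)$. If $p_i<p_j$, then $0<w_j-w_i<\Lambda(z_j-z_i)$.
\end{enumerate}
Moreover, let $J_p(z):=H_1(\Lambda z-p)-H_0(z)$. If there is $c_0>0$ such that $J_p-c_0|\cdot|^2$ is convex on $\Sigma_p$ for every $p$, then $\nabla\phi$ is $\Lambda$-Lipschitz.
\end{lem}

\begin{proof}
Write $z=\sum_kt_kx^k$ as a convex combination of minimizers. Then $y^k:=\nabla\phi(x^k)=\Lambda x^k-p$, so $w=\sum t_ky^k\in\mathcal B$. By monotonicity,
\[
0\le\sum t_k(x^k-x)\cdot(y^k-\nabla\phi(x))=(z-x)\cdot(w-\nabla\phi(x))+\Lambda^{-1}\sum t_k|y^k-w|^2 .
\]
This gives (a).

In (b), only the positivity of $w_j-w_i$ needs a proof. Let $p_i<p_j$. Comparing $x^k$ with its image under the transposition $(i\,j)$ gives $x^k_j\ge x_i^k$. By symmetry and strict convexity of $\phi$, the number $y_j^k-y_i^k$ has the same sign as $x_j^k-x_i^k$. They cannot both vanish, since $p=\Lambda x^k-y^k$. So both are positive, and we average over $k$.

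For the last claim we show that $u$ coincides with its convex envelope $u^{**}$. Since $u$ is superlinear, every $z$ is a convex combination $\sum t_kx^k$ of minimizers of $u-p\cdot x$, where $p\in\partial u^{**}(z)$, and $u^{**}(z)=\sum t_ku(x^k)$. With $s^2:=\sum t_k|x^k-z|^2$,
\begin{equation}\label{eq:gap}
(u-u^{**})(z)=\sum t_k\phi(x^k)-\phi(z)-\tfrac\Lambda2s^2\le Rs-\tfrac\Lambda2s^2 .
\end{equation}
Thus $\theta:=\sup(u-u^{**})$ is finite. Assume that $\theta>0$. For $\alpha>0$, let $z$ maximize $u-u^{**}-\alpha\phi$. If $\alpha$ is small then $(u-u^{**})(z)\ge\theta/2$, so $s\ge\theta/(2R)$ by \eqref{eq:gap}.

We have $u^{**}(z+h)\le\sum t_ku(x^k+h)$, with equality at $h=0$. Hence the function
\[
h\mapsto\sum t_k\phi(x^k+h)-(1+\alpha)\phi(z+h)
\]
is maximal at $0$. This gives $w=(1+\alpha)\nabla\phi(z)$ and $\sum t_kD^2\phi(x^k)\le(1+\alpha)D^2\phi(z)$. By \eqref{eq:MA} and the concavity of $\log\det$,
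\[
J_p(z)+c_0s^2\le\sum t_kJ_p(x^k)\le N\alpha+H_1\Big(\frac w{1+\alpha}\Big)-H_0(z)\le J_p(z)+\alpha\big(N+R\operatorname{Lip}H_1\big).
\]
This is impossible for small $\alpha$. So $u$ is convex, that is, $D^2\phi\le\Lambda$.
\end{proof}

To apply the lemma we regularize the interaction. We replace $|x_i-x_j|^\beta$ by $(|x_i-x_j|+\eps)^\beta$ in the source, and $|y_i-y_j|^\beta$ by $(|y_i-y_j|+\Lambda\eps)^\beta$ in the target. The ratio $\Lambda$ between the two cutoffs is essential. By (b), a pair with $p_i=p_j$ then contributes a constant to $J_p$, even across $\{z_i=z_j\}$. Any other pair contributes a smooth function on $\Sigma_p$. In both cases the second derivative of the contribution in a direction $e$ is
\begin{equation}\label{eq:pair}
\beta(e_j-e_i)^2\bigg[\frac{\Lambda^2}{(|w_j-w_i|+\Lambda\eps)^2}-\frac1{(|z_j-z_i|+\eps)^2}\bigg]\ge0 .
\end{equation}
For fixed $N$, the regularized measures converge in total variation as $\eps\to0$. A Lipschitz bound on optimal maps survives such a limit, by tightness, the Arzel\`a--Ascoli theorem and the uniqueness of the optimal map.

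\begin{proof}[Proof of Proposition \ref{prop:sharp}(1)]
Take $\Lambda>\sqrt{\kappa_1/\kappa_0}$, regularize, and restrict the target to $\mathcal B$. By \eqref{eq:pair}, $D^2J_p\ge N(\Lambda^2\kappa_0-\kappa_1)>0$ on $\Sigma_p$. Apply Lemma \ref{lem:max}, then let $\eps\to0$ and $R\to\infty$.
\end{proof}

\subsection{Penalizing the two models}
For non-convex potentials, Lemma \ref{lem:coer} provides convexity only near equilibrium, so we penalize the other configurations of the target. This creates concave kinks on the hyperplanes $\{y_i=y_j\}$. We compensate for them by a stronger penalization of the source.

Given $r_0>0$ and $\Lambda\ge1$, set $A:=2+2\|\tilde U''\|_\infty$, $B:=2L_0A\Lambda$, $R:=4\sqrt N$, and
\[
\Pi_U(y):=\tfrac A2N^2\big(d_U(y)-r_0\big)_+^2,\qquad\Pi_V(x):=\tfrac B2N^2\big(d_V(x)-\Lambda^{-1}\big)_+^2 .
\]
Define probability measures $\tilde\PP\propto e^{-\Pi_V}\PP_{\tilde V}^N$ and $\tilde{\mathbb Q}\propto1_{\mathcal B}\,e^{-\Pi_U}\PP_{\tilde U}^N$. By \eqref{eq:loc}, both normalizing constants are $1+O(e^{-cN})$.

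\begin{prop}\label{prop:pen}
There are $r_0$ and $\Lambda$, independent of $N$, such that the optimal map $\tilde T$ from $\tilde\PP$ to $\tilde{\mathbb Q}$ is $\Lambda$-Lipschitz on $\R^N$ for large $N$.
\end{prop}

We regularize the interaction in $\tilde\PP$ and $\tilde{\mathbb Q}$ as above, and use the notation of Lemma \ref{lem:max}. The parameters are chosen in the order $r_0,\Lambda,N,\eps$.

Set $r_1:=c_1\eta^{3/2}/12$. Then
\begin{equation}\label{eq:far}
z\in\overline\Omega,\quad d_V(z)\le r_1,\quad j-i\ge\eta N\qquad\Longrightarrow\qquad z_j-z_i\ge c_1\eta/4 .
\end{equation}
Indeed, otherwise \eqref{eq:quant} would give at least $\eta N/2$ indices $k\in[i,j]$ with $|z_k-\gamma^V_k|\ge c_1\eta/8$.

\begin{lem}\label{lem:macro}
There is $r_0\in(0,\eta/2]$ such that, for $\Lambda$ large, then $N$ large, then $\eps$ small, all the pairs $(z,w)$ of Lemma \ref{lem:max} satisfy
\[
\text{\rm(i)}\ \ d_U(w)\le2r_0\ \Rightarrow\ d_V(z)\le r_1,\qquad\qquad\text{\rm(ii)}\ \ d_V(z)\le2/\Lambda\ \Rightarrow\ d_U(w)\le r_0 .
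\]
\end{lem}

\begin{proof}
By (b) and symmetry we may assume that $z,w\in\overline\Omega$. The bound \eqref{eq:W2} holds for $\tilde\PP$, and with $d_U$ for $\tilde{\mathbb Q}$, with a function $c(\cdot)$ which does not depend on $r_0$ or $\Lambda$.

We need a lower bound as well. Let $s,\theta\in(0,1/4]$, and let $\xi\in\R^N$ satisfy $|\xi|=s\sqrt N$ and $\xi_j-\xi_i\ge-\theta(\gamma^U_j-\gamma^U_i)$ for $i<j$. The cube $\mathcal C:=\gamma^U+\xi+[0,N^{-2}]^N$ lies in $\Omega\cap\mathcal B$. On it,
\[
y_j-y_i\ge(1-2\theta)(\gamma_j^U-\gamma_i^U),\qquad\sum\tilde U(y_i)\le\sum\tilde U(\gamma_i^U)+CsN .
\]
By \eqref{eq:quant} and dominated convergence, the energy of $\gamma^U$ is $N^2I_U(\mu_U)+o(N^2)$. So (LD1) gives, uniformly in $\xi$,
\begin{equation}\label{eq:cube}
N^{-2}\log\tilde{\mathbb Q}(\mathcal C)\ge-C(s+\theta)-As^2-o(1),
\end{equation}
with $C$ independent of $r_0$ and $\Lambda$. The same holds for $\tilde\PP$, with $\gamma^V$ and $B$ in place of $\gamma^U$ and $A$. All these bounds persist for the regularized measures when $\eps$ is small in terms of $N$.

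Suppose that (i) fails. Take $\xi:=s\sqrt N(z-\gamma^V)/|z-\gamma^V|$, which is admissible with $\theta=L_0s/r_1$. Fix $s$ so small that $s,\theta\le1/4$ and $C(s+\theta)+As^2<c(r_1/4)$, and set $r_0:=\min(s/12,\eta/2)$. For $y\in\mathcal C$ we then have $|y-w-\xi|\le|\xi|/4$. Let $x:=(\nabla\phi)^{-1}(y)\in\Omega$. If $d_V(x)\le r_1/4$, then $|x-\gamma^V|\le|z-\gamma^V|/4$, and so
\[
(z-x)\cdot(y-w)\ge\tfrac7{16}|z-\gamma^V||\xi|\ge\tfrac7{16}r_1sN .
\]
For large $\Lambda$ this contradicts (a), since $R^2/\Lambda=16N/\Lambda$. So the preimage of $\mathcal C$ lies in $\{d_V>r_1/4\}$. This is incompatible with \eqref{eq:cube} and \eqref{eq:W2}.

Suppose that (ii) fails. We exchange the roles of the two measures, taking $s:=\Lambda^{-3/4}$, $\xi:=s\sqrt N(w-\gamma^U)/|w-\gamma^U|$ and $\theta=L_0s/r_0$. The same argument gives a contradiction provided that $s,\theta\le1/4$ and
\[
3/\Lambda\le s/4,\qquad\tfrac7{16}r_0s>16/\Lambda,\qquad C(s+\theta)+Bs^2<c(r_0/4).
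\]
All these conditions hold for large $\Lambda$, because $Bs^2=2L_0A\Lambda^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pen}]
We check that $J_p$ is uniformly convex along a segment $z(t)$ in $\Sigma_p$ with $\dot z=e$. By (b), the segment splits into finitely many pieces, on each of which one permutation orders both $z$ and $w$.

On one piece we may assume that $z,w\in\overline\Omega$. In $\overline\Omega$ both penalizations are convex and $C^{1,1}$. Moreover $D^2\Pi_V\le BN$, and $D^2\Pi_U\ge AN/2$ where $d_U\ge2r_0$. If $d_U(w)\ge2r_0$, we drop all the terms \eqref{eq:pair} and get
\[
\ddot J_p\ge N|e|^2(\Lambda^2-B-\|\tilde V''\|_\infty).
\]
If $d_U(w)\le2r_0$, we keep the terms \eqref{eq:pair} with $j-i\ge\eta N$. We bound their positive part, together with the contribution of $\tilde U$, by Lemma \ref{lem:coer}, taking $\Lambda\eps\le\eta$. We bound their negative part by Lemma \ref{lem:macro}(i) and \eqref{eq:far}. This gives
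\[
\ddot J_p\ge N|e|^2\big(\eta\Lambda^2-B-\|\tilde V''\|_\infty-16\beta(c_1\eta)^{-2}\big).
\]
Since $B$ is linear in $\Lambda$, we have $\ddot J_p\ge N|e|^2$ in both cases once $\Lambda$ is large.

At a junction between two pieces, only $\Pi_U(w)-\Pi_V(z)$ can have a kink. We have
\[
Nd_V(z)^2=|z|^2+|\gamma^V|^2-2\gamma_1^V\sum_iz_i-2\sum_{k<N}(\gamma^V_{k+1}-\gamma^V_k)\sum_{i>k}z_i^\uparrow .
\]
The function $\sum_{i>k}z_i^\uparrow$ is convex, so its derivative in $t$ has a jump $j_k\ge0$. The corresponding jump for $w$ is $\Lambda j_k$. Therefore $\dot J_p$ jumps by
\[
N\sum_{k<N}j_k\bigg[B\Big(1-\frac1{\Lambda d_V(z)}\Big)_+(\gamma_{k+1}^V-\gamma_k^V)-\Lambda A\Big(1-\frac{r_0}{d_U(w)}\Big)_+(\gamma_{k+1}^U-\gamma_k^U)\bigg].
\]
If $d_U(w)>r_0$, then $d_V(z)>2/\Lambda$ by Lemma \ref{lem:macro}(ii). So each bracket is nonnegative, by \eqref{eq:quant} and the choice of $B$. Lemma \ref{lem:max} now applies, and we let $\eps\to0$.
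\end{proof}

\section{From approximate to exact transport}\label{sec:stab}

In this section $T=T^N=\nabla\phi^N$, and $\E$ is the expectation under $P_V$. Second derivatives of convex functions are taken in the sense of Alexandrov. We recall from \cite{Mc} that an optimal map between two densities satisfies the Monge--Amp\`ere equation almost everywhere, and that the derivative of its inverse is the inverse of its derivative.

\subsection{A stability estimate}

\begin{lem}\label{lem:stab}
Let $\hat T=\nabla\psi$, with $\psi$ convex on $\R^N$ and $|\hat T|\le C\sqrt N$. Let $G\subset\Omega$ be a Borel set on which $0<D\hat T\le C$ and $\hat T\in\cK_U(\delta_1)$, and on which
\begin{equation}\label{eq:R}
\cR:=H_U(\hat T)-H_V-\log\det D\hat T
\end{equation}
satisfies $|\cR|\le N$. Then
\[
\E\Big[N|T-\hat T|^2+1_G\min\big(1,\|DT-D\hat T\|_{HS}^2\big)\Big]\le C\big(\E[1_G\cR]\big)_++N^C\big(P_V(G^c)+e^{-cN}\big)^c .
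\]
\end{lem}

\begin{proof}
Let $\chi_U(y):=\min\big(1,(2-2\delta_1^{-1}\max_i|y_i-\gamma_i^U|)_+\big)$ and $\varrho_U:=\chi_Ue^{-H_U}1_\Omega$. This is a continuous, compactly supported function in $W^{1,1}(\R^N)$. Let $\phi^*$ be the Legendre transform of $\phi^N$. Denoting mollifications by subscripts,
\[
\int\tr\big(D^2\psi_\eps(\nabla\phi^*_{\eps'})\,D^2\phi^*_{\eps'}\big)\varrho_U\,dy=-\int\nabla\psi_\eps(\nabla\phi^*_{\eps'})\cdot\nabla\varrho_U\,dy .
\]
Let $\eps'\to0$ and then $\eps\to0$. The integrands converge almost everywhere, because $\nabla\phi^*$ sends $P_U$ to the absolutely continuous measure $P_V$. We use Fatou's lemma on the left, where the trace is nonnegative, and dominated convergence on the right. We then subtract $N\int\varrho_U=-\int y\cdot\nabla\varrho_U$ and set $y=T(\lambda)$. With $X:=D\hat T(DT)^{-1}$, this gives
\begin{equation}\label{eq:ibp}
\E\Big[\chi_U(T)(\tr X-N)-(\hat T-T)\cdot(\chi_U\nabla H_U-\nabla\chi_U)(T)\Big]\le0 .
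\end{equation}

Let $G':=G\cap T^{-1}(\cK_U(\delta_1/4))$, so that $P_V(G\setminus G')\le e^{-cN}$. On $G'$ we have $H_U(\hat T)-H_U(T)=\cR+\log\det X$. By \eqref{eq:convex}, the integrand in \eqref{eq:ibp} is there at least
\[
\big(\tr X-N-\log\det X\big)+\tfrac{\eta N}2|\hat T-T|^2-\cR .
\]
The eigenvalues $\alpha_i$ of $X$ are positive, and
\[
\sum(\alpha_i-1-\log\alpha_i)\ge c\min\Big(1,\sum(\alpha_i^{-1}-1)^2\Big)\ge c\min\big(1,\|DT-D\hat T\|_{HS}^2\big),
\]
where the last step uses $D\hat T\le C$.

Outside $G'$ the integrand is at least $-CN\big(1+(1_{\cK_U(\delta_1)}|\nabla H_U|)(T)\big)$. By H\"older's inequality and \eqref{eq:rep}, this contributes at most $N^CP_V(G'^c)^c$. By \eqref{eq:loc}, the same bound holds for $\E[1_{G'^c}N|T-\hat T|^2]$. Finally $\E[1_{G'}\cR]\le\E[1_G\cR]+Ne^{-cN}$.
\end{proof}

\subsection{Regularity of the optimal map}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
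Let $\tilde T$ be given by Proposition \ref{prop:pen}. It commutes with permutations. Let $\delta:=\min(\delta_1,r_0,1/\Lambda)$. The ordered versions of $\tilde\PP$ and $\tilde{\mathbb Q}$ have densities $(1+O(e^{-cN}))e^{-H_V}$ on $\cK_V(\delta)$ and $(1+O(e^{-cN}))e^{-H_U}$ on $\cK_U(\delta)$. So Lemma \ref{lem:stab} applies to $\tilde T$, with $G=\cK_V(\delta)\cap\tilde T^{-1}(\cK_U(\delta))$ minus a null set, $P_V(G^c)\le e^{-cN}$, and $\cR=O(e^{-cN})$.

Set $F:=T-\tilde T$. The lemma and interpolation with \eqref{eq:loc} give $\|F\|_{L^q(P_V)}\le e^{-c_qN}$ for every $q<\infty$. They also give a set $G_1\subset\Omega$ with $P_V(G_1^c)\le e^{-cN}$ on which the matrix-valued measure $DF$ has a density of norm at most $e^{-cN}$.

We first bound the whole measure $DF$, using the operator norm. Since $DT\ge0$ and $0\le D\tilde T\le\Lambda$, we have $|DF|\le\operatorname{div}F+(N+1)\Lambda\,dx$ as measures. Define $\varrho_V$ like $\varrho_U$. By \eqref{eq:rep} and H\"older's inequality,
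\[
\int\varrho_V\,d(\operatorname{div}F)=-\int F\cdot\nabla\varrho_V\,dx=O(e^{-cN}).
\]
The part of the first integral over $G_1$ is $O(e^{-cN})$, hence so is the part over $G_1^c$. Therefore
\begin{equation}\label{eq:BV}
\int\varrho_V\,d|DF|\le e^{-cN}.
\end{equation}

Let $\eps:=e^{-c'N}$ with $c'$ small. Let $G_2$ be the set of $x\in\cK_V(\delta_1/4)$ at which $\phi^N$ is differentiable, $|F(x)|\le\eps$, and all gaps exceed $\sqrt\eps$. By Markov's inequality and \eqref{eq:rep}, $P_V(G_2^c)\le e^{-cN}$. For $x\in G_2$, the ratio $\varrho_V/\varrho_V(x)$ lies in $[1/2,2]$ on $B(x,N\eps)$. Set
\[
\mathcal M(x):=\sup_{s\le N\eps}\frac{|DF|(B(x,s))}{|B(x,s)|}.
\]
The centered maximal operator on $\R^N$ has weak $(1,1)$ norm at most $CN$ \cite{SS}. On $G_2\cap\{2^k\le\varrho_V<2^{k+1}\}$, we apply this to the restriction of $|DF|$ to $\{2^{k-1}\le\varrho_V\le2^{k+2}\}$. Summing over $k\in\mathbb Z$ and using \eqref{eq:BV},
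\[
P_V\big(G_2\cap\{\mathcal M>1/N\}\big)\le CN^2\int\varrho_V\,d|DF|\le e^{-cN}.
\]

Let $G_3$ be the orbit of $G_2\cap\{\mathcal M\le1/N\}$ under permutations, and let $x,x'\in G_3$. If $|x-x'|\ge\eps$, then $|F(x)-F(x')|\le2|x-x'|$. Otherwise $x$ and $x'$ are ordered in the same way, and we may assume that both are in $\Omega$. Let $s:=N|x-x'|$. Integration along rays shows that the average of $|F-F(x)|$ over $B(x,s)$ is at most $s\mathcal M(x)$ \cite[Lemma 3.81]{AFP}, and similarly for $x'$. The balls $B(x,s)$ and $B(x',s)$ share a fraction at least $(1-\frac1{2N})^N\ge\frac12$ of their volume. Hence
\[
|F(x)-F(x')|\le2s\big(\mathcal M(x)+\mathcal M(x')\big)\le4|x-x'| .
\]
So $T$ is $(\Lambda+4)$-Lipschitz on $G_3$.

Exchanging $V$ and $U$ gives a similar set $G_3^*$ for $T^{-1}$, and we take $G_N:=G_3\cap T^{-1}(G_3^*)$. The last assertion follows by taking for $\lambda'$ the image of $\lambda$ under a transposition.
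\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}(2)]
Here $\mu_V$ is the semicircle law on $[-2,2]$. Choose $W\in C_c^\infty((2,\infty))$ such that $\cJ_V+W$ is positive on $(2,\infty)$, at least $2\alpha$ on $[3,4]$, and equal to $\alpha$ at $5$. Then $U:=V+W$ has $\mu_U=\mu_V$ and $\cJ_U=\cJ_V+W$.

Let $F$ be an $e^{o(N)}$-Lipschitz extension, from $G_N$ to $\R^N$, of the largest component of the given map. Set $\Theta:=\min(1,(F-3)_+)$ and $\eps_N:=\PP_V^N(G_N^c)$. We may assume that $\eps_N\le1/4$. By (LD2),
\[
P_V(\Theta=0)\ge\tfrac12,\quad P_V(\Theta=1)\ge e^{-\alpha N-o(N)}-\eps_N,\quad P_V(0<\Theta<1)\le e^{-2\alpha N+o(N)}+\eps_N .
\]
Since $D^2H_V\ge\beta N/2$ on $\Omega$, the measure $P_V$ satisfies a Poincar\'e inequality with constant $2/(\beta N)$. Applied to $\Theta$, it gives $e^{-\alpha N-o(N)}\le e^{o(N)}(e^{-2\alpha N}+\eps_N)$, which is the claim.
\end{proof}

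\section{Constructing an approximate solution to the Monge--Amp\`ere equation}\label{sec:approx}

We now work under the assumptions of Theorem \ref{thm:exp}, and denote by $r\in\{6,20,\infty\}$ the regularity of the potentials. We write $\mu=\mu_V$, and $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\mu)$. Set
\[
G:=\cK_V(N^{-3/5})\cap\{\|M_N\|\le(\log N)^2\}.
\]
This section is devoted to the following result.

\begin{prop}\label{prop:key}
There are $\tau_1,\dots,\tau_K$ of the form given in Theorem \ref{thm:exp}, satisfying \eqref{eq:tails}, such that $\hat T^N=\nabla\psi$ has the following properties.
\begin{enumerate}
\item For some $\delta>0$, on $\overline{\cK_V(\delta)}$ we have $c\le D^2\psi\le C$, and $\hat T^{N,j}-\hat T^{N,i}$ has the sign of $\lambda_j-\lambda_i$.
\item For some constant $C_N$, the function \eqref{eq:R} satisfies $|\cR-C_N|\le CN^{-K}(1+\|M_N\|)^{K+2}$ on $G$.
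\end{enumerate}
\end{prop}

\subsection{Controlling the fluctuations}
As in \cite{BFG}, let $\Xi_Vg(x):=V'(x)g(x)-\beta\int g[x,y]\,d\mu(y)$. On $(-2,2)$ this equals $\beta\,PV\!\int\frac{g(y)}{x-y}d\mu(y)$. The Chebyshev polynomials $u_n(2\cos\theta):=\sin((n+1)\theta)/\sin\theta$ satisfy
\begin{equation}\label{eq:cheb}
PV\!\int_{-2}^2\frac{u_n(y)\sqrt{4-y^2}}{2\cos\theta-y}\,dy=2\pi\cos((n+1)\theta).
\end{equation}
This yields Tricomi's formula \cite{Tr}: for smooth $f$, the function $\Xi_Vg-f$ is constant on $[-2,2]$ when
\begin{equation}\label{eq:tri}
g(x)=\frac1{\beta\pi^2S_V(x)}\int_{-2}^2f[x,y]\frac{dy}{\sqrt{4-y^2}} .
\end{equation}

We also use the rigidity theorem of Bourgade, Erd\H os and Yau \cite[Theorem 2.4]{BEY2}. It applies for any $\beta>0$ to a one-cut non-critical potential in $C^4(\R)$ whose second derivative is bounded below. It states that, for any $a>0$, the bound $|\lambda_k-\gamma_k|\le N^{-2/3+a}\min(k,N+1-k)^{-1/3}$ fails with probability at most $e^{-N^c}$. We apply it to $\tilde V$ with $a=1/80$, and set $h(x):=M_N((-\infty,x])$. With $P_V$-probability at least $1-e^{-N^c}$,
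\begin{equation}\label{eq:rig}
\lambda\in\cK_V(N^{-5/8})\qquad\text{and}\qquad\|h\|_{L^1(\R)}\le CN^{1/80}.
\end{equation}

\begin{lem}\label{lem:MN}
The function $\lambda\mapsto\|M_N\|$ is $C\sqrt N$-Lipschitz, and it satisfies the tail bound in \eqref{eq:tails}.
\end{lem}

\begin{proof}
Let $f:=e^{i\xi\cdot}$ and $\langle\xi\rangle:=1+|\xi|$. The function $\lambda\mapsto M_N(f)$ is $|\xi|\sqrt N$-Lipschitz, which gives the first claim.

We show that $|\E M_N(f)|\le C\langle\xi\rangle^{5/4}$. For $\langle\xi\rangle\ge N^{1/20}$ this follows from \eqref{eq:rig}. Otherwise, extend the function $g$ of \eqref{eq:tri} to a function supported near $[-2,2]$, with $\|g\|_{C^j}\le C\langle\xi\rangle^{j+1}$ for $j\le3$. Integration by parts gives the loop equation
\[
\E M_N(\Xi_Vg)=\E\Big[\big(1-\tfrac\beta2\big)L_N(g')+\tfrac\beta{2N}M_N^{\otimes2}(g[\cdot,\cdot])\Big].
\]
The complement of \eqref{eq:rig} contributes $o(1)$. On \eqref{eq:rig}, since $\Xi_Vg-f$ is $C^2$ and constant on $[-2,2]$,
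\[
|M_N(\Xi_Vg-f)|\le CN\cdot N^{-5/4}\langle\xi\rangle^4=o(1).
\]
Also, $L_N(g')-\mu(g')$ and $N^{-1}M_N^{\otimes2}(g[\cdot,\cdot])$ are bounded by $CN^{-1}(1+\|h\|_{L^1})^2\|g\|_{C^3}=o(1)$. Finally $|\mu(g')|\le\|\rho_V'\|_{L^1}\|g\|_\infty\le C\langle\xi\rangle$. This proves the bound on the mean.

By \eqref{eq:convex}, the law $P_V$ conditioned on $\cK_V(\delta_1)$ is $\eta N$-uniformly log-concave. Under it, $\sqrt N$-Lipschitz functions have bounded variance and Gaussian concentration (see for instance \cite{Ca}). The conditioning changes $\E M_N(f)$ by $O(e^{-cN})$. So under this law $\E\|M_N\|^2\le C\int\langle\xi\rangle^{5/2-4}d\xi<\infty$, and the tail bound follows.
\end{proof}

\subsection{Solving the equation $\sA\sG\sA=\sH$}
Here $r\ge20$. Let $\sN$ be the operator defined by $\sN u_n=(n+1)u_n$. For an integer $s\ge0$, let $\cW^s\subset L^2(\mu)$ be the domain of $\sN^s$. Equivalently, $f\in\cW^s$ when $\sin\theta\,f(2\cos\theta)$ belongs to $H^s$ of the circle. Functions in $C^s([-2,2])$ belong to $\cW^s$ and act on it by multiplication. By Markov's inequality for polynomials,
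\begin{equation}\label{eq:markov}
\|u_n\|_{C^j([-2,2])}\le C_j(n+1)^{2j+1},\qquad\text{so that}\qquad\cW^{2j+2}\subset C^j([-2,2]).
\end{equation}

Let $\sH f=\sH_Vf:=\pi\beta\,\sN(S_Vf)$. This operator is self-adjoint in $L^2(\mu)$, with domain $\cW^1$. For $f\in C^6$, \eqref{eq:cheb} and a direct differentiation give, on $(-2,2)$,
\[
\sH f=(\Xi_Vf)'=V''f+\beta\,PV\!\int\frac{f(\cdot)-f(y)}{(\cdot-y)^2}\,d\mu(y),\qquad\text{so that}\qquad\langle f,\sH f\rangle=\cH_V[f].
\]

Let $\sD$ be the multiplication by $T_0'$. As in \cite{Sh}, let $\ell(x,y):=\log T_0[x,y]$, which is $C^{r-2}$. Let $\sE$ be the integral operator on $L^2(\mu)$ with kernel $-\beta\partial_1\partial_2\ell\in C^{r-4}$. Define
\begin{equation}\label{eq:G}
\sG:=\sD^{-1}(\sH+\sE)\sD^{-1},\qquad\Xi f:=\big(\Xi_U(f\circ T_0^{-1})\big)\circ T_0 .
\end{equation}
Since $\partial_2\ell(x,y)=\frac1{x-y}-\frac{T_0'(y)}{T_0(x)-T_0(y)}$, we have $\Xi(\sD f)=\Xi_Vf-\beta\int\partial_2\ell(\cdot,y)f(y)\,d\mu(y)$ on $[-2,2]$. Differentiating, we get for $f\in C^6$
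\begin{equation}\label{eq:XiG}
(\Xi f)'=\sD\sG f,\qquad\sG f=\big(\sH_U(f\circ T_0^{-1})\big)\circ T_0,\qquad\langle f,\sG f\rangle=\cH_U[f\circ T_0^{-1}].
\end{equation}
Thus $\sG$ is also self-adjoint with domain $\cW^1$, and $\sG,\sH\ge c$ by Lemma \ref{lem:pos}. By \eqref{eq:G}, $\sG$ is an isomorphism from $\cW^{s+1}$ onto $\cW^s$ for $s\le r-4$.

The operators $\sH$ and $\sG$ are the Hessians of the two energies. The next lemma solves the equation which, in finite dimension, defines the optimal map between the corresponding Gaussian measures.

\begin{lem}\label{lem:A}
There is a bounded self-adjoint operator $\sA\ge c$, preserving $\cW^1$, such that $\sA\sG\sA=\sH$. The operator $\sZ:=\sA-\sD$ has a symmetric kernel $\zeta(x,y)=\sum\zeta_{nl}u_n(x)u_l(y)$ with
\begin{equation}\label{eq:zeta}
\sum_{n,l}(1+n+l)^{2s}\zeta_{nl}^2<\infty\qquad\text{for all integers }s\le r-4 .
\end{equation}
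For such $s$, $\sA$ is an isomorphism of $\cW^s$. Moreover $\zeta\in C^6([-2,2]^2)$, and $\zeta$ is smooth if $r=\infty$.
\end{lem}

\begin{proof}
Write $\asymp$ for two-sided operator inequalities up to constants. As the domains coincide, $\sH^{-2}\asymp\sG^{-2}$. The square root is operator monotone, so $\sH^{-1}\asymp\sG^{-1}$. For the same reason,
\[
(\sG^{-1/2}\sH^{-1}\sG^{-1/2})^{1/2}\asymp\sG^{-1}.
\]
Hence the left hand side equals $\sG^{-1/2}\sA^{-1}\sG^{-1/2}$ for some $\sA\asymp\mathrm{Id}$. Squaring gives $\sA^{-1}\sG^{-1}\sA^{-1}=\sH^{-1}$. So $\sA\cW^1=\cW^1$ and $\sA\sG\sA=\sH$.

By \eqref{eq:G}, on $\cW^1$ we have
\[
(\sD\sG)\sZ+\sZ(\sG\sA)=\sA\sG\sA-\sD\sG\sD=-\sE .
\]
The operators $\sD\sG$ and $\sG\sA$ are self-adjoint and bounded below by $c$ for the equivalent scalar products $\langle\sD^{-1}\cdot,\cdot\rangle$ and $\langle\sA\cdot,\cdot\rangle$ respectively. Differentiating $e^{-t\sD\sG}\sZ e^{-t\sG\sA}$ in $t$ therefore gives
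\[
\sZ=-\int_0^\infty e^{-t\sD\sG}\,\sE\,e^{-t\sG\sA}\,dt .
\]
For $s\le r-4$, the power $(\sD\sG)^s$ is an isomorphism from $\cW^s$ onto $L^2(\mu)$, and $(\sD\sG)^s\sE$ is Hilbert--Schmidt. By the formula, so is $(\sD\sG)^s\sZ$, and hence so is $\sN^s\sZ$. Since $\sZ$ is symmetric, this gives \eqref{eq:zeta}.

The claim on $\cW^s$ follows from $\sA^{-1}=\sD^{-1}(\mathrm{Id}-\sZ\sA^{-1})$. By \eqref{eq:markov} and Cauchy--Schwarz, \eqref{eq:zeta} with $s=2j+4$ implies $\zeta\in C^j$.
\end{proof}

\subsection{Finding the equations for $\tau_1,\dots,\tau_K$}
Fix a compact interval $I$, containing $[-2,2]$ in its interior, such that $V$ is $C^r$ near $I$ and $U$ is $C^r$ near $T_0(I)$. For a measure $m$ on $I$ we have $|m(F)|\le C\|m\|\|F\|_{C^2(I)}$. Iterating,
\begin{equation}\label{eq:multi}
|m^{\otimes n}(F)|\le(C\|m\|)^n\max_{a_1,\dots,a_n\le2}\|\partial_1^{a_1}\cdots\partial_n^{a_n}F\|_{L^\infty(I^n)} .
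\end{equation}
From now on $m$ has total mass zero. A \emph{polynomial} is a finite sum $\cF(m)=\sum_nm^{\otimes n}(F_n)$ with symmetric kernels. We set
\[
\nabla\cF(x):=\sum_nn\,m^{\otimes(n-1)}(\partial_1F_n(x,\cdot)),\qquad\nabla^2\cF(x,y):=\sum_nn(n-1)\,m^{\otimes(n-2)}(\partial_1\partial_2F_n(x,y,\cdot)).
\]

Our ansatz is
\[
\psi(\lambda):=\sum_i\int_0^{\lambda_i}T_0(x)\,dx+\sum_{k=1}^KN^{-k}\cF_k(M_N),\qquad\deg\cF_k\le k+1,\qquad\tau_k:=\nabla\cF_k .
\]
For $k\ge2$ the kernels will be smooth. We take $\cF_1(m):=m(F_1)+\frac12m^{\otimes2}(F_2)$, with $F_1(x):=\int_{-2}^xv$ and $F_2(x,y):=\int_{-2}^x\int_{-2}^y\zeta$, where $v\in C^6$ is still to be chosen. Thus
\begin{equation}\label{eq:tau1}
\tau_1(x;m)=v(x)+\int\Big(\int_{-2}^y\zeta(x,y')\,dy'\Big)dm(y),\qquad\nabla^2\cF_1=\zeta .
\end{equation}
Functions on $[-2,2]^n$ are extended with the same regularity and symmetry, and the kernels are cut off outside a neighborhood of $I^n$. The first bound in \eqref{eq:tails} then follows as \eqref{eq:multi} does.

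Let $t=1/N$, $m=M_N$ and $L:=\mu+tm$. Set $\sigma:=T_0+\sum_kt^k\tau_k$ and $\kappa:=\sum_kt^{k-1}\nabla^2\cF_k$. Then
\begin{equation}\label{eq:Dpsi}
\partial_i\psi=\sigma(\lambda_i),\qquad\partial_i\partial_j\psi=\sigma'(\lambda_i)\delta_{ij}+t\kappa(\lambda_i,\lambda_j).
\end{equation}
Both $\sigma$ and $\kappa$ are polynomials in $(t,tm)$, equal to $T_0$ and $\zeta$ at the origin. When $K=0$, read $\zeta=0$ and $\sA=\sD$.

We can already prove Proposition \ref{prop:key}(1). On $\overline{\cK_V(\delta)}$ we have $\|tm\|\le C(\delta+t)$, so $\sigma'\ge c$ on $I$ if $\delta$ is small. Given $e\in\R^N$, let $f$ be the function equal to $e_i$ on $(\gamma^V_{i-1},\gamma^V_i]$. Then $N\langle f,f\rangle=|e|^2$, and by \eqref{eq:Dpsi}
\[
e\cdot D^2\psi\,e=N\langle f,\sA f\rangle+O\big((\delta+t)|e|^2\big).
\]
Since $c\le\sA\le C$, the claim follows for small $\delta$.

Inserting \eqref{eq:Dpsi} in \eqref{eq:R}, we find that $\cR=\mathrm{const}+t^{-2}\Psi(t,tm)$, where
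\begin{gather*}
\Psi:=\mathcal E(\sigma,L)-t\big(1-\tfrac\beta2\big)L(\log\sigma')-t^2\log\Big|\Delta\Big(\frac{\kappa(x,y)}{\sigma'(x)},L\Big)\Big|,\\
\mathcal E(\sigma,L):=L(U\circ\sigma-V)-\tfrac\beta2L^{\otimes2}(\log\sigma[\cdot,\cdot]),\qquad\Delta(k,L):=\sum_{n\ge0}\frac1{n!}L^{\otimes n}\big(\det[k(x_i,x_j)]_{i,j\le n}\big).
\end{gather*}
By \eqref{eq:multi} and Hadamard's inequality, the $n$-th term of the Fredholm series $\Delta$ is at most $n^{n/2}(C\|L\|\|k\|_{C^4})^n/n!$. So $\Delta$ is an entire function of $(k,L)$. It does not vanish at $(t,tm)=(0,0)$, because $\mathrm{Id}+\sD^{-1}\sZ=\sD^{-1}\sA$ is invertible. Near $T_0$ in $C^5(I)$, the map $\sigma\mapsto\log\sigma[\cdot,\cdot]\in C^4(I^2)$ is analytic, and $\sigma\mapsto U\circ\sigma\in C^2(I)$ is $C^{K+2}$.

Therefore $\Psi$ has bounded derivatives up to order $K+2$ where $|t|+\|tm\|$ is small. On $G$, Taylor's formula gives
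\begin{equation}\label{eq:taylor}
\cR=\mathrm{const}+\sum_{j=-1}^{K-1}N^{-j}\cR_j(M_N)+O\big(N^{-K}(1+\|M_N\|)^{K+2}\big),
\end{equation}
where $\cR_j$ is a polynomial of degree at most $j+2$ which does not depend on $N$. If $r=\infty$ its kernels are smooth, since the same Hadamard bound applies with any number of derivatives.

We now compute these polynomials. Since $(T_0)_\#\mu=\mu_U$ minimizes $I_U$, we have $\partial_\sigma\mathcal E(T_0,\mu)=0$. At the same point, using \eqref{eq:XiG},
\begin{gather*}
\partial_L\mathcal E[m]=m(\cJ_U\circ T_0-\cJ_V),\qquad\partial_L^2\mathcal E[m,m]=-\beta m^{\otimes2}(\ell),\\
\partial_\sigma\partial_L\mathcal E[\tau,m]=m(\Xi\tau),\qquad\partial_\sigma^2\mathcal E[\tau,\tau]=\langle\tau,\sG\tau\rangle .
\end{gather*}
Hence, up to constants, $\cR_{-1}=m(\cJ_U\circ T_0-\cJ_V)$ and
\begin{equation}\label{eq:R0}
\cR_0=\tfrac12\langle\tau_1,\sG\tau_1\rangle+m(\Xi\tau_1)-\tfrac\beta2m^{\otimes2}(\ell)-\big(1-\tfrac\beta2\big)\big[m(\log T_0')+\mu(\tau_1'/T_0')\big].
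\end{equation}
The kernel of $\cR_{-1}$ is $U\circ T_0-V-\beta\int\ell(\cdot,y)\,d\mu(y)$ up to a constant, so it is $C^{r-2}$. The kernels of $\cR_0$ are $C^5$, because those of $\tau_1$ are $C^6$ and each term loses at most one derivative.

For $1\le j\le K-1$, the polynomial $\cR_j$ is the sum of a polynomial determined by $\cF_1,\dots,\cF_j$ and of $\mathcal L\cF_{j+1}$, where
\begin{equation}\label{eq:L}
\mathcal L\cF:=\langle\tau_1,\sG\nabla\cF\rangle+m(\Xi\nabla\cF)-\big(1-\tfrac\beta2\big)\mu\big((\nabla\cF)'/T_0'\big)-\tr(\sA^{-1}\nabla^2\cF).
\end{equation}
The polynomial $\cF_{j+2}$ does not appear, since $\partial_\sigma\mathcal E(T_0,\mu)=0$.

\subsection{Solving the equations}
For $f\in C^1([-2,2])$ let $m_f:=-(f\rho_V)'dx$, so that $m_f(F)=\langle F',f\rangle$. We call a polynomial \emph{negligible} if it is constant on the measures $m_f$.

Consider a negligible polynomial of degree $n$ with $C^j$ kernels. As $m$ has mass zero, we may normalize its kernels of positive degree so that they vanish when one variable equals $-2$. The measures $m_f$ approximate weakly any $\delta_x-\delta_{-2}$ with $x\in[-2,2]$. So, by polarization, these kernels vanish when all the variables are in $[-2,2]$. By Taylor's formula, the value of the polynomial at $M_N$ on $G$ is
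\[
\mathrm{const}+O(N^{n-3j/5}).
\]
For the term $N\cR_{-1}$ in \eqref{eq:taylor}, the error is then $O(N^{2-3(r-2)/5})$. For $\cR_0$ it is $O(N^{-1})$. If $r=\infty$, all such errors are smaller than any power of $1/N$. In every case they are $O(N^{-K})$. So Proposition \ref{prop:key}(2) follows once $\cR_{-1},\dots,\cR_{K-1}$ are negligible.

The polynomial $\cR_{-1}$ is negligible because both effective potentials vanish on $[-2,2]$.

For $m=m_f$ we have $\tau_1=v+\sZ f$. By \eqref{eq:XiG} and \eqref{eq:G}, formula \eqref{eq:R0} becomes
\[
\cR_0(m_f)=\tfrac12\big\langle v+\sA f,\sG(v+\sA f)\big\rangle-\tfrac12\langle f,\sH f\rangle-\big(1-\tfrac\beta2\big)\langle b,f\rangle+\mathrm{const},
\]
where
\[
b(y):=(\log T_0')'(y)+\int\frac{\partial_1\zeta(x,y)}{T_0'(x)}\,d\mu(x).
\]
The quadratic part vanishes by Lemma \ref{lem:A}. The linear part vanishes if we choose
\[
v:=\big(1-\tfrac\beta2\big)\,\sG^{-1}\sA^{-1}b .
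\]
An integration by parts gives $|\mu(u_n'/T_0')|\le C(n+1)$. So \eqref{eq:zeta} with $s=16$ and Cauchy--Schwarz show that $b\in\cW^{14}$. Hence $v\in\cW^{15}\subset C^6$, as required. If $r=\infty$, then $v$ is smooth.

Finally let $r=\infty$. It suffices to show that, modulo negligible polynomials, every smooth polynomial equals $\mathcal L\cF$ for a smooth $\cF$ of no larger degree. Let $\cF=m^{\otimes n}(F)$ with $n\ge1$, and let $\varphi:=\partial_1\cdots\partial_nF$, so that $\cF(m_f)=\langle\varphi,f^{\otimes n}\rangle$. At $m_f$, the first two terms of \eqref{eq:L} add up to $\langle v+\sA f,\sG\nabla\cF\rangle$. Therefore
\[
\mathcal L\cF(m_f)=\Big\langle\sum_{i=1}^n(\sA\sG)_i\,\varphi,\ f^{\otimes n}\Big\rangle+\text{terms of degree less than }n,
\]
where the subscript indicates the variable on which the operator acts.

The operator $\sA\sG$ is self-adjoint and bounded below by $c$ for $\langle\sA^{-1}\cdot,\cdot\rangle$, and its $s$-th power has domain $\cW^s$. So $\sum_i(\sA\sG)_i$ has a bounded inverse, which commutes with permutations and with each $(\sA\sG)_i$. This inverse preserves the intersection of the domains of all the powers $(\sA\sG)_i^s$. By \eqref{eq:markov}, this intersection is $C^\infty([-2,2]^n)$. We can thus solve for $\varphi$, and we conclude by descending induction on the degree. This defines $\cF_2,\dots,\cF_K$ in turn, and completes the proof of Proposition \ref{prop:key}.

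\section{Transport and universality}\label{sec:univ}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Write $\hat T=\hat T^N$. By symmetry we may work with the ordered laws. We write $O(N^{-\infty})$ for a quantity smaller than any power of $1/N$. By \eqref{eq:rig} and Lemma \ref{lem:MN}, $P_V(G^c)=O(N^{-\infty})$.

We first show that
\begin{equation}\label{eq:onto}
P_U(\hat T(G))=1-O(N^{-\infty}).
\end{equation}
It suffices to prove that $\hat T(G)$ contains every $y\in\cK_U(N^{-5/8})$ with $\|\sum_i\delta_{y_i}-N\mu_U\|\le\log N$. Let $x^0_i:=T_0^{-1}(y_i)$. The norm $\|\cdot\|$ is dual to that of $H^2(\R)$, on which composition with $T_0^{-1}$ is bounded. So $\|M_N(x^0)\|\le C\log N$, and $|\hat T(x^0)-y|\le CN^{-1/2}\log N$.

Let $x$ minimize $\psi(x)-x\cdot y$ on $\overline{\cK_V(\delta)}$. By uniform convexity, $|x-x^0|\le CN^{-1/2}\log N$. Hence the constraints $|x_i-\gamma_i^V|\le\delta$ are not saturated, and $\|M_N(x)\|\le C\log N$. Suppose that $x_i=\dots=x_j$, with $i<j$, were a maximal block of equal coordinates. Moving $x_i$ to the left and $x_j$ to the right would change the functional at the rate $y_i-y_j<0$, which is impossible. So $x$ is an interior point and $\hat T(x)=y$. This gives $|T_0(x_i)-y_i|\le CN^{-1}\log N$, so that $x\in G$. This proves \eqref{eq:onto}.

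Since $\hat T$ is injective on $G$, the change of variables formula gives
\begin{equation}\label{eq:cv}
\hat T_\#(1_Ge^{-\cR}P_V)=1_{\hat T(G)}P_U,\qquad\text{so that}\qquad\E[1_Ge^{-\cR}]=1-O(N^{-\infty}).
\end{equation}
Let $K\ge1$. Then $\cR-C_N=o(1)$ uniformly on $G$, and $\E[1_G(\cR-C_N)^2]\le CN^{-2K}$ by Proposition \ref{prop:key} and Lemma \ref{lem:MN}. So \eqref{eq:cv} forces $C_N=O(N^{-K})$. It follows that $\E[1_G|1-e^{-\cR}|]\le CN^{-K}$, which gives the total variation bound. Using $s\le1-e^{-s}+s^2$ for $|s|\le1$, we also get
\begin{equation}\label{eq:ent}
\E[1_G\cR]\le CN^{-2K}.
\end{equation}

Let $K=0$, so that $\hat T=T_0^{\otimes N}$ and the total variation bound is trivial. For a large constant $C_1$, both $G\cap\{\|M_N\|\le C_1\}$ and its image have probability at least $1/2$, and $\cR-C_N$ is bounded on this set. So \eqref{eq:cv} gives $|C_N|\le C$, and \eqref{eq:ent} holds again.

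Now extend the restriction of $\psi$ to $\overline{\cK_V(\delta)}$ to $\R^N$, as the supremum of its tangent planes. The extension is convex and $C\sqrt N$-Lipschitz, and it agrees with $\psi$ near $G$. Lemma \ref{lem:stab} and \eqref{eq:ent} give
\[
\E\Big[1_G\Big(N|T^N-\hat T|^2+\min\big(1,\|DT^N-D\hat T\|_{HS}^2\big)\Big)\Big]\le CN^{-2K}.
\]
Since $|\hat T(\lambda)|\le|\lambda|+N^C$, the contribution of $G^c$ is $O(N^{-\infty})$ by \eqref{eq:loc}. This proves \eqref{eq:main} and \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:univ}]
Take $K=1$. By \eqref{eq:main2}, at a cost $C\|f\|_\infty/N$ we may replace $P_U$ by $\hat T_\#P_V$ and restrict to $G$. There,
\[
\hat T^{i+k}-\hat T^i=\sigma[\lambda_i,\lambda_{i+k}](\lambda_{i+k}-\lambda_i),\qquad\big|\sigma[\lambda_i,\lambda_{i+k}]-T_0'(\lambda_i)\big|\le C(\lambda_{i+k}-\lambda_i)+C\frac{1+\|M_N\|}N .
\]
As $\sigma',T_0'\ge c$, both integrands vanish unless $\lambda_{i+n}-\lambda_i\le C_f/N$. In that case they differ by at most $C_f(1+\|M_N\|)/N$. Since $\E\|M_N\|\le C$, the first bound follows.

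At the edge, replacing $\hat T^k$ by $T_0(\lambda_k)$ costs $C_fN^{-1/3}\E(1+\|M_N\|)$. Since $T_0(a_V)=a_U$, the two remaining integrands vanish unless $|\lambda_k-a_V|\le C_fN^{-2/3}$ for all $k\le n$. In that case a Taylor expansion of $T_0$ shows that they differ by at most $C_fN^{-2/3}$.
\end{proof}

\end{document}
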